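\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Large perturbations of the Dirac solution]{On large perturbations of the Dirac delta solution of the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent{\bf Abstract}\\
We prove that the self-similar solution of the one-dimensional renormalized cubic Schr\"odinger equation issued from a Dirac mass is asymptotically stable under arbitrarily large perturbations, for both signs of the nonlinearity. After a conformal transformation the perturbation is only assumed to be in $H^1$. We obtain wave operators and asymptotic completeness in all of $H^1$, the optimal bound for the potential energy, and a necessary and sufficient condition for modified scattering. The corresponding vortex filaments form a corner with the unperturbed angle.

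\medskip\noindent{\bf R\'esum\'e}\\
Nous montrons la stabilit\'e asymptotique de la solution auto-similaire de l'\'equation de Schr\"odinger cubique renormalis\'ee issue d'une masse de Dirac, dans les cas focalisant et d\'efocalisant. Apr\`es transformation conforme, la perturbation est une fonction quelconque de $H^1$, sans condition de petitesse.}

\section{Introduction}

Our subject is the behavior, as $t$ decreases to zero, of solutions of
\begin{equation}\label{nls}
iu_t+u_{xx}+\sigma\Big(|u|^2-\frac{a^2}{t}\Big)u=0,\qquad x\in\R,\quad 0<t\le1.
\end{equation}
Here $a>0$, and $\sigma=1$ (focusing case) or $\sigma=-1$ (defocusing case). The function
$$u_a(t,x)=\frac{a}{\sqrt t}\,e^{i\frac{x^2}{4t}}$$
is a solution, and it converges to a multiple of the Dirac mass. This datum is critical. The cubic equation is well posed in $H^s$ for all $s>-\frac12$, by Harrop-Griffiths, Killip and Vi\c san \cite{HKV}, and ill posed for the Dirac mass, by Kenig, Ponce and Vega \cite{KPV}. For $\sigma=1$ the Hasimoto transformation \cite{Ha} sends $u_a$ to the self-similar vortex filament of Guti\'errez, Rivas and Vega \cite{GRV}, which has a corner at time zero.

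To study perturbations of $u_a$ one sets
\begin{equation}\label{conf}
u(t,x)=\frac{e^{i\frac{x^2}{4t}}}{\sqrt t}\,\overline v\Big(\frac1t,\frac xt\Big),
\end{equation}
and the question becomes the large time behavior of
\begin{equation}\label{gp}
\left\{\begin{array}{rcl}
iv_t+v_{xx}+\dfrac\sigma t\left(|v|^2-a^2\right)v&=&0,\\[2mm]
v(1,x)&=&a+\eps_0(x).
\end{array}\right.
\end{equation}
Any other positive initial time reduces to $t=1$ by scaling.

We first review the earlier results. Banica and Vega \cite[Theorem 1.3]{BV0}, working with the complex conjugate of \eqref{gp}, showed that for $\sigma=-1$ and any $\eps_0\in H^1$ the solution is global, $\|v_x(t)\|_2$ is bounded, and
\begin{equation}\label{old}
\liminf_{t\to\infty}\frac1t\int\left(|v(t,x)|^2-a^2\right)^2dx=0.
\end{equation}
Their bound for $\|v(t)-a\|_2$ is $C\sqrt t$. They later constructed modified wave operators for small asymptotic states \cite{BV1}. In \cite{BV2} they proved modified scattering in $L^2$, for both signs, when
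\begin{equation}\label{Xgamma}
\|\eps_0\|_2+\big\||\xi|^{2\gamma}\hat\eps_0\big\|_{L^\infty(|\xi|\le1)}\quad\text{is small with respect to }a,\qquad 0\le\gamma<\tfrac14 .
\end{equation}
For small, regular and localized perturbations they described the corner of the filament in \cite{BV3}; see also \cite{BV4} and the recent notes \cite{DMV}. To our knowledge the asymptotic behavior for large data has not been determined, for either sign.

We determine it here for all $\eps_0\in H^1$. The comparison is with the linearized equation
\begin{equation}\label{lin}
i\ell_t+\ell_{xx}+\frac{2\sigma a^2}{t}\Re\ell=0 .
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $a>0$, $\sigma=\pm1$ and $\eps_0\in H^1$. Then \eqref{gp} has a unique solution $v=a+\eps$ with $\eps\in\mathcal C((0,\infty),H^1)$.

i) There is a unique solution $\ell\in\mathcal C([1,\infty),H^1)$ of \eqref{lin} such that $\eps(t)-\ell(t)\to0$ in $H^1$ as $t\to\infty$. It satisfies
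\begin{equation}\label{rate}
\|\eps(t)-\ell(t)\|_{H^1}\le C\,t^{-\frac14}(1+\log t)^2,\qquad t\ge1,
\end{equation}
with $C$ depending only on $a$ and on a bound for $\|\eps_0\|_{H^1}$. The map $\eps_0\mapsto\ell(1)$ is a bijection of $H^1$ onto itself.

ii) As $t\to\infty$, $\|v_x(t)\|_2$ remains bounded, $\|v(t)-a\|_\infty\to0$, and
\begin{equation}\label{new}
\|v(t)-a\|_2=o(\log t),\qquad\int\left(|v(t,x)|^2-a^2\right)^2dx=o(\log^2t).
\end{equation}
Both bounds are optimal: if $\omega>0$ and $\omega(t)\to0$, there is $\eps_0\in H^1$ for which neither $\|v(t)-a\|_2$ nor $\||v(t)|^2-a^2\|_2$ is $O(\omega(t)\log t)$.
\end{theorem}

A natural question is then whether $\eps$ behaves like a free wave with a logarithmic phase correction. We write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$.

\begin{theorem}\label{scat}
For every $\eps_0\in H^1$ there is $u_+$, with $\hat u_+\in L^1$ and $\xi\hat u_+\in L^2$, such that
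$$\ell_+(t)=e^{i\sigma a^2\log t}e^{it\partial_x^2}u_+$$
satisfies $\|\partial_x(\eps(t)-\ell_+(t))\|_2\to0$ as $t\to\infty$. If
\begin{equation}\label{log}
\int_{-1}^1\big|\widehat{\Re\eps_0}(\xi)\big|^2\log^2|\xi|\,d\xi<\infty,
\end{equation}
then $u_+\in H^1$ and $\|\eps(t)-\ell_+(t)\|_{H^1}\to0$. If \eqref{log} fails, then $\|\eps(t)\|_2\to\infty$.
\end{theorem}

\begin{remark}
By \eqref{conf}, the solution of \eqref{nls} satisfies, as $t\downarrow0$,
$$\sup_x\Big|\frac{u(t,x)}{u_a(t,x)}-1\Big|\to0,\qquad\big\|t|u(t)|^2-a^2\big\|_2=o\big(\sqrt t\,|\log t|\big).$$
Under \eqref{log}, the usual $L^2$ asymptotics of the free evolution give
$$e^{-i\sigma a^2\log t}\big(u(t)-u_a(t)\big)\longrightarrow\overline{(4\pi i)^{-1/2}\,\hat u_+(\cdot/2)}\quad\text{in }L^2.$$
This describes the limit at $t=0$, which was left aside in \cite{BV0}.
\end{remark}

\begin{remark}
The hypothesis $\eps_0\in H^1$ is exactly that of \cite{BV0}. Condition \eqref{log} holds whenever the norm in \eqref{Xgamma} is finite. On the other hand the small data of \cite{BV2} need not have a derivative in $L^2$, and we do not treat such data.
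\end{remark}

Finally, we have a geometric consequence. Let $\sigma=1$, and let $\eps_0\in H^4$ be of any size. Let $\chi$ be a solution of the binormal flow $\chi_t=\chi_x\wedge\chi_{xx}$ on $0<t\le1$ with filament function $\sqrt2\,u$, constructed from the parallel frame as in \cite[\S2]{BV3}.

\begin{corollary}\label{corner}
There is a curve $\chi_0$ such that $|\chi(t,x)-\chi_0(x)|\le C\sqrt t$. As $h\downarrow0$, the angle between the chords $\chi_0(h)-\chi_0(0)$ and $\chi_0(-h)-\chi_0(0)$ tends to the angle $\vartheta$ of the unperturbed corner, given by $\sin\frac\vartheta2=e^{-\pi a^2}$.
\end{corollary}

Let us describe the proof. The scale invariant size of the perturbation is $t^{-1/4}\|\eps(t)\|_2$, and the energy law does not make it small. We use instead the Zakharov--Shabat system \cite{ZS}, whose scattering data are conserved. Seen at the scale $\sqrt t$, these data converge to those of $u_a$. From this we deduce that the mass of $\eps(t)$ on any interval of length $\sqrt t$ is $O(t^\delta)$ for every $\delta>0$, and the rest is a perturbation argument. We need neither to solve an inverse problem nor to exclude solitons.

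Several tools are borrowed. Parabolic cylinder functions are the classical model for the cubic equation \cite{Its,DZ}, and the unperturbed filament was studied by integrable methods in \cite{GL}. A geometric form of our conservation law, for one value of the spectral parameter, appears in \cite[\S3]{BV3}. Lemma \ref{hardy} is a weighted form of the positivity argument in Zhou's vanishing lemma \cite{Zh}. The transport estimate in \S2 is the elementary half of the Benamou--Brenier formula \cite{BB}, and \S5 refines the linear analysis of \cite[\S2]{BV2}. For the focusing equation with constant coefficients, global existence on a nonzero background is the subject of the recent preprints \cite{KWXZ,At}.

The plan is the following. In \S2 we prove global existence with a polynomial bound. The scattering data are introduced in \S3 and used in \S4 to control the local mass. The linearized equation is studied in \S5, and the theorems are proved in \S6. Corollary \ref{corner} is proved in \S7, and \S8 contains a lemma on the unperturbed system.

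Unless otherwise stated, constants depend only on $a$, on a bound for $\|\eps_0\|_{H^1}$, and on the exponents being considered. We write $\br x=(1+x^2)^{1/2}$.

\section{Global existence in $H^1$}

\subsection{A priori estimates}
Set $\rho=|v|^2-a^2=2a\Re\eps+|\eps|^2$. The equation for $\eps$ is
\begin{equation}\label{eqeps}
i\eps_t+\eps_{xx}+\frac{2\sigma a^2}t\Re\eps+\frac\sigma tN(\eps)=0,\qquad N(\eps)=a\eps^2+2a|\eps|^2+|\eps|^2\eps .
\end{equation}
Since $H^1$ is an algebra, the standard local theory applies. There is a unique local solution, which depends continuously on the datum and can be continued as long as its $H^1$ norm is bounded. Schwartz data give smooth solutions with values in the Schwartz class. We prove the a priori bounds of Propositions \ref{poly} and \ref{locmass} and of Lemma \ref{small} for Schwartz data. They extend to $H^1$ by approximation.

We denote
$$M(t)=\|\eps(t)\|_2,\qquad D(t)=\|\eps_x(t)\|_2,\qquad Z(t)=t^{-\frac12}\|\rho(t)\|_2 .$$
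As in \cite{BV0}, the energy $E=\frac12D^2-\frac\sigma4Z^2$ satisfies $E'=\frac{\sigma}{4t}Z^2$, and $\frac12(M^2)'=\frac{\sigma a}t\int\rho\Im\eps$. Hence
\begin{equation}\label{laws}
D^2\le C+\frac12Z^2+\frac12\Big|\int_1^tZ^2\,\frac{ds}s\Big|,\qquad |(M^2)'|\le\frac{2a}{\sqrt t}MZ .
\end{equation}

Divide $\R$ into intervals $I$ of length $\sqrt t$, and let $m_I=\int_I|\eps|^2$ and $D_I=\|\eps_x\|_{L^2(I)}$. Then
\begin{equation}\label{sob}
\|\eps\|_{L^\infty(I)}^2\le t^{-\frac12}m_I+2m_I^{\frac12}D_I .
\end{equation}
Since $tZ^2\le8a^2M^2+2\|\eps\|_4^4$, Young's inequality gives
\begin{equation}\label{Z}
Z^2\le D^2+C\Big(\frac{M^2}t+\frac1{t^2}\sum_Im_I^3\Big).
\end{equation}

\subsection{A polynomial bound}

\begin{prop}\label{poly}
The solution exists for all $t>0$, and $\|\eps(t)\|_{H^1}\le C\max(t,1/t)^{C}$.
\end{prop}

\begin{proof}
Let $W(t)=|\int_1^tD(s)\,ds|$. We first show that
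\begin{equation}\label{transport}
\sum_Im_I^3\le C\left(tM^2+W^2\right).
\end{equation}
The density $n=1+|v|^2$ solves $n_t+(nw)_x=0$, where $w=2\Im(\overline vv_x)/n$ satisfies $nw^2\le4|v_x|^2$. Let $X(t,\cdot)$ be the flow of $w$, with $X(1,x)=x$. It is an increasing diffeomorphism and $n(t,X)X_x=n(1,x)\ge1$. Therefore
$$\int|X_t|^2dx\le\int w(t,X)^2n(1,x)\,dx=\int nw^2\,dx\le4D^2,$$
and $\int|X(t,x)-x|^2dx\le4W^2$.

Let $J$ be the preimage of $I$ by $X(t,\cdot)$. These intervals are disjoint, and
$$m_I\le C\int_In(t)=C\int_Jn(1)\le C|J|.$$
If $|J|\le4|I|$, then $m_I^3\le Ct\,m_I$. Otherwise at least half of $J$ lies at distance at least $|J|/8$ from $I$, so that $m_I^3\le C|J|^3\le C\int_J|X(t,x)-x|^2dx$. Summing over $I$ gives \eqref{transport}.

Now set
$$\Theta=1+\frac{M^2}t+\frac{W^2}{t^2}+\Big|\int_1^tZ^2\,\frac{ds}s\Big|.$$
From \eqref{laws}, \eqref{Z} and \eqref{transport} we get $D^2+Z^2\le C\Theta$, and then $|\Theta'|\le C\Theta/t$. Thus $\Theta\le C\max(t,1/t)^C$, and $M^2+D^2\le C(1+t)\Theta$.
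\end{proof}

\section{The scattering data}

\subsection{Jost solutions}
Let
$$\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q(w)=\frac1{\sqrt2}\begin{pmatrix}0&w\\-\sigma\overline w&0\end{pmatrix}.$$
For a Schwartz function $g$ and a spectral parameter $y$ with $\Im y\ge0$, we write $z=x-y$ and $\theta=z^2/8$, and we consider the system
\begin{equation}\label{zs}
\partial_x\Psi=\Big(\frac{iz}4\Sigma+Q(a+g(x))\Big)\Psi .
\end{equation}
When $g=0$, Lemma \ref{tech} provides solutions $\Phi_0=e^{i\theta}\phi_0(z)$ and $\Psi_0=e^{-i\theta}\psi_0(z)$. The vectors $\phi_0,\psi_0$ are bounded for $\Im z\le0$, and $\det(\phi_0,\psi_0)=A_0=e^{-\sigma\pi a^2}$.

For general $g$ we define the solutions $\Phi=e^{i\theta}\phi$ and $\Psi=e^{-i\theta}\psi$ by variation of constants. With $\mathcal N=(\phi_0,\psi_0)$, and with $z',\theta'$ the values of $z,\theta$ at $x'$, this reads
\begin{align*}
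\phi(x)&=\phi_0(z)+\int_{-\infty}^x\mathcal N(z)\operatorname{diag}\big(1,e^{-2i(\theta-\theta')}\big)\mathcal N(z')^{-1}Q(g(x'))\phi(x')\,dx',\\
\psi(x)&=\psi_0(z)-\int_x^\infty\mathcal N(z)\operatorname{diag}\big(e^{2i(\theta-\theta')},1\big)\mathcal N(z')^{-1}Q(g(x'))\psi(x')\,dx'.
\end{align*}
Both exponentials have modulus $e^{-|x-x'|\Im y/2}\le1$, so the Volterra series converge uniformly. Let $\mathcal H$ be the class of bounded continuous functions on $\Im y\ge0$ that are holomorphic in the interior. For each $x$, the components of $\phi(x,\cdot)$ and $\psi(x,\cdot)$ belong to $\mathcal H$, and so does
$$A(y)=\det(\phi,\psi),$$
which is independent of $x$. The bounds here depend on $\|g\|_1$ and will only be used qualitatively.

\begin{lemma}\label{nozero}
If $\sigma=-1$, then $|A(y)|\ge1$ for $\Im y\ge0$.
\end{lemma}

\begin{proof}
From \eqref{zs},
$$\partial_x(|\phi_1|^2-|\phi_2|^2)=\Im y\,|\phi_2|^2,\qquad\partial_x(|\psi_2|^2-|\psi_1|^2)=-\Im y\,|\psi_1|^2 .$$
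By Lemma \ref{tech} these two differences tend to $1$ at $-\infty$ and at $+\infty$ respectively, so both are at least $1$. Hence
$$|A|\ge(1+|\phi_2|^2)^{\frac12}(1+|\psi_1|^2)^{\frac12}-|\phi_2||\psi_1|\ge1.\qedhere$$
\end{proof}

\subsection{Estimates on the real line}
Let $y$ be real. The map $\J(f_1,f_2)=(\overline f_2,-\sigma\overline f_1)$ preserves the solutions of \eqref{zs}. The quantity $|f_1|^2+\sigma|f_2|^2$ is constant along solutions, and equals $1$ for $\Phi$ and for $\J\Psi$. In particular $\det(\J\Psi,\Psi)=1$, and $|\psi|=1$ when $\sigma=1$. Expanding $\Phi$ in the basis $(\J\Psi,\Psi)$ defines $B(y)$ such that
\begin{equation}\label{jump}
\phi=A\,\J\psi+B\,e^{-2i\theta}\psi,\qquad|A|^2+\sigma|B|^2=1 .
\end{equation}
We write $A[g],B[g]$ when needed. For $g=0$ these are constants $A_0,B_0$.

The matrix $P(z)=(\J\Psi_0,\Psi_0)$ is bounded on $\R$ and has determinant one. Let $\Omega_\pm(x,y)$ be the solutions of
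$$\partial_x\Omega=\mathcal B\,\Omega,\qquad\mathcal B=P(z)^{-1}Q(g(x))P(z),\qquad\Omega_\pm(\pm\infty,y)=\mathrm{Id}.$$
They have determinant one. Comparing the behaviors at $\pm\infty$, we get $(\J\Psi,\Psi)=P\Omega_+$ and $\Phi=P\Omega_-(A_0,B_0)^T$. Therefore
\begin{equation}\label{AB}
(A,B)^T=\Omega_+^{-1}\Omega_-\,(A_0,B_0)^T .
\end{equation}

\begin{lemma}\label{direct}
For $2<p\le\infty$,
$$\sup_x\|\Omega_\pm(x,\cdot)-\mathrm{Id}\|_p+\|A-A_0\|_p+\|B-B_0\|_p\le C,$$
where $C$ depends only on $a$, $p$ and a bound for $\|g\|_{H^1}$.
\end{lemma}

\begin{proof}
For $L\ge1$ set
$$X=\frac{-2iz}{L^2+z^2}\,Q(g)\Sigma,\qquad Y=P^{-1}XP .$$
We fix $L$, in terms of $a$ and the bound for $\|g\|_{H^1}$, so that $|Y|\le\frac12$. We have
$$Y_x=P^{-1}\Big(X_x+\Big[X,\frac{iz}4\Sigma+Q(a)\Big]\Big)P,\qquad\Big[X,\frac{iz}4\Sigma\Big]=\frac{z^2}{L^2+z^2}\,Q(g).$$
Thus $R=\mathcal B-Y_x-Y\mathcal B$ satisfies $|R|\le C(|g|+|g'|)\br z^{-1}$. Moreover $|Y|\le C|g|\br z^{-1}$, and
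$$(\mathrm{Id}-Y)\Omega_\pm=\mathrm{Id}+\int_{\pm\infty}^xR\,\Omega_\pm\,dx' .$$
Since $\int|R|\,dx\le C$, Gronwall's lemma bounds $\Omega_\pm$. Then
$$|\Omega_\pm(x,y)-\mathrm{Id}|\le C\frac{|g(x)|}{\br{x-y}}+C\int\frac{|g(x')|+|g'(x')|}{\br{x'-y}}\,dx'.$$
The function $\br\cdot^{-1}$ is in $L^q$ for all $q>1$, so Young's inequality gives the $L^p$ bound. The bounds for $A$ and $B$ follow from \eqref{AB}.
\end{proof}

\subsection{The conservation law}
For a Schwartz solution of \eqref{eqeps} we set $g_t(x)=\eps(t,\sqrt t\,x)$.

\begin{lemma}\label{cons}
For real $y$ and $t>0$, $A[g_t](y)=A[\eps_0](\sqrt t\,y)$ and $B[g_t](y)=B[\eps_0](\sqrt t\,y)$.
\end{lemma}

\begin{proof}
Fix $y\in\R$, let $k=\frac{x-y}{4t}$, and define
$$U=ik\Sigma+t^{-\frac12}Q(v),\qquad V=-2kU+t^{-\frac12}Q(iv_x)+\frac{i\sigma\rho}{2t}\Sigma .$$
We claim that $U_t-V_x+[U,V]=0$. Let $q=v/\sqrt{2t}$. The first row of the left hand side is
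$$i(k_t+4kk_x),\qquad q_t-iq_{xx}+2k_xq-\frac{i\sigma\rho}tq .$$
The first entry vanishes by the choice of $k$, and the second one by \eqref{gp}. The second row is determined by the first.

Let $U_0$ and $V_0=-2kU_0$ be the matrices corresponding to $v=a$. Then $P=P(\frac{x-y}{\sqrt t})$ solves both $P_x=U_0P$ and $P_t=V_0P$. Consequently the matrices $\mathcal B=P^{-1}(U-U_0)P$ and $\mathcal C=P^{-1}(V-V_0)P$ satisfy
$$\mathcal B_t-\mathcal C_x+[\mathcal B,\mathcal C]=0 .$$
They decay rapidly in $x$, and so does $\mathcal B_t$.

The functions $\Omega=\Omega_\pm[g_t](x/\sqrt t,y/\sqrt t)$ solve $\Omega_x=\mathcal B\Omega$. The matrix $\Omega_t-\mathcal C\Omega$ solves the same equation and tends to zero at $\pm\infty$, so it vanishes. Hence $\Omega_+^{-1}\Omega_-$, evaluated at $y/\sqrt t$, is independent of $t$. We conclude by \eqref{AB}.
\end{proof}

\section{The local mass}

The goal of this section is the following estimate, on which both theorems rest.

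\begin{prop}\label{locmass}
For every $\delta>0$, every $t\ge1$ and every interval $I$ of length $\sqrt t$,
$$\|\eps(t)\|_{L^2(I)}\le C_\delta\,t^\delta .$$
\end{prop}

\subsection{From the scattering data to the Jost solutions}
For a Schwartz function $g$ and $0<\gamma<1$, let
$$f(x,y)=\psi(x,y)-\psi_0(x-y),\qquad\eta_\gamma^2=\sup_x\int_\R\frac{|f(x,y)|^2}{\br{x-y}^\gamma}\,dy .$$
This is finite by Lemma \ref{direct}. We set
$$r_*=0\quad\text{if }\sigma=1,\qquad r_*=\|B/A\|_\infty=\big(1-\|A\|_\infty^{-2}\big)^{\frac12}\quad\text{if }\sigma=-1,$$
the norms being taken on $\R$.

\begin{lemma}\label{hardy}
If $\cos\frac{\pi\gamma}2>r_*$, and $p>2$ is defined by $1-\frac2p=\frac\gamma2$, then
$$\Big(\cos\frac{\pi\gamma}2-r_*\Big)\,\eta_\gamma\le C(a)\left(\|A-A_0\|_p+\|B-B_0\|_p\right).$$
\end{lemma}

\begin{proof}
Fix $x$. Subtracting from \eqref{jump} the same relation for $g=0$, we obtain on the real line
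\begin{equation}\label{diff}
h=\J f+r\,e^{-2i\theta}f+F,
\end{equation}
with the following definitions. If $\sigma=1$,
$$h=\frac{\phi-\phi_0}{A_0},\qquad r=\frac{B_0}{A_0},\qquad F=\frac{(A-A_0)\J\psi+(B-B_0)e^{-2i\theta}\psi}{A_0}.$$
If $\sigma=-1$,
$$h=\frac\phi A-\frac{\phi_0}{A_0},\qquad r=\frac BA,\qquad F=\Big(\frac BA-\frac{B_0}{A_0}\Big)e^{-2i\theta}\psi_0 .$$
We use $|\psi|=1$ in the first case and Lemma \ref{nozero} in the second. In both cases the components of $h$ and $f$ are in $\mathcal H$, and
$$|F|\le C(a)\left(|A-A_0|+|B-B_0|\right).$$
By Lemma \ref{direct} and \eqref{diff}, $f$ and $h$ belong to $L^q(\R)$ for all $q>2$.

Consider the bilinear form $\{h,f\}=h_1f_2-\sigma h_2f_1$. It satisfies
$$|\{h,f\}|\le|h||f|,\qquad\{\J f,f\}=|f|^2,\qquad\{f,f\}=(1-\sigma)f_1f_2 .$$
In particular $|r\{f,f\}|\le r_*|f|^2$ for both signs. The weight $w(y)=(1-i(y-x))^{-\gamma}$ is in $\mathcal H$. On the real line, $|w|=\br{x-y}^{-\gamma}$ and $\Re w\ge\cos\frac{\pi\gamma}2\,|w|$.

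The function $\{h,f\}w$ belongs to $\mathcal H\cap L^1(\R)$, so its integral over $\R$ is zero. To see this, multiply by $(1-isy)^{-2}$, apply Cauchy's theorem, and let $s\downarrow0$. Inserting \eqref{diff} and taking the real part, we get
$$\Big(\cos\frac{\pi\gamma}2-r_*\Big)\int|f|^2|w|\,dy\le\int|F||f||w|\,dy .$$
We conclude by the Cauchy--Schwarz inequality, since
$$\int|F|^2|w|\,dy\le\|F\|_p^2\,\|w\|_{2/\gamma}=\pi^{\gamma/2}\|F\|_p^2.\qedhere$$
\end{proof}

\subsection{From the Jost solutions to the potential}

\begin{lemma}\label{inverse}
There is $h_0=h_0(a)\in(0,1]$ such that, for all intervals $I$ of length $h_0$ and all $K\ge2$,
$$\|g\|_{L^2(I)}\le C(a)\,K^{\frac\gamma2}\eta_\gamma\left(1+\|g\|_{L^2(I)}\right)+C(a)\,K^{-\frac12}\|g\|_{H^1}.$$
\end{lemma}

\begin{proof}
In this proof the constants depend only on $a$. For real $y$ let
$$S=e^{-i\theta\Sigma}P,\qquad\Delta=e^{-i\theta\Sigma}\big((\J\Psi,\Psi)-P\big).$$
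Then $|\Delta|\le C|f|$, and
$$S_x=Q(ae^{-2i\theta})S,\qquad\Delta_x=Q\big((a+g)e^{-2i\theta}\big)\Delta+Q(ge^{-2i\theta})S .$$
The matrices $S$, $S^{-1}$ and $S_x$ are bounded. Write $I=[x_1,x_2]$, and for $s\in I$ set
$$b(s,y)=\int_s^{x_2}e^{-i\frac{(x-y)^2}4}g(x)\,dx .$$
An integration by parts gives
$$\int_IQ(ge^{-2i\theta})S\,dx=Q(b(x_1,y))\,S\big|_{x=x_1}+\int_IQ(b(x,y))\,S_x\,dx .$$
Integrating the equation of $\Delta$ over $I$, we therefore obtain
$$|b(x_1,y)|\le C\Big(|f(x_1,y)|+|f(x_2,y)|+\int_I(a+|g(x)|)|f(x,y)|\,dx+\int_I|b(x,y)|\,dx\Big).$$
By Plancherel's theorem, $\|b(s,\cdot)\|_2^2=4\pi\int_s^{x_2}|g|^2$. Minkowski's inequality then yields
$$\|b(x_1,\cdot)\|_{L^2(|y-x_1|\le K)}\le CK^{\frac\gamma2}\eta_\gamma\left(1+\|g\|_{L^2(I)}\right)+Ch_0\|g\|_{L^2(I)}.$$
For $|y-x_1|\ge K$ the phase in $b$ is not stationary, and integrating by parts gives $|b(x_1,y)|\le C\|g\|_{H^1}/|y-x_1|$. This region contributes at most $CK^{-1/2}\|g\|_{H^1}$ to the $L^2$ norm. We add the two bounds and choose $h_0$ small enough to absorb the term $Ch_0\|g\|_{L^2(I)}$.
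\end{proof}

\subsection{Proof of Proposition \ref{locmass}}
We take $g=g_t$, and we may assume $\delta<\frac14$. By Proposition \ref{poly}, $\|g_t\|_{H^1}\le Ct^\kappa$ for some $\kappa>0$. By Lemma \ref{cons}, $r_*$ is independent of $t$. By Lemma \ref{direct} applied to $\eps_0$, we have $1-r_*\ge1/C$. We fix $\gamma\in(0,1)$ so small that
$$\cos\frac{\pi\gamma}2\ge\frac{1+r_*}2,\qquad\gamma(\kappa+1)\le\delta .$$
Lemmas \ref{cons} and \ref{direct} give
$$\|A[g_t]-A_0\|_p+\|B[g_t]-B_0\|_p\le Ct^{-\frac1{2p}}=Ct^{-\frac14+\frac\gamma8}.$$
By Lemma \ref{hardy}, $\eta_\gamma\le Ct^{-\frac14+\frac\gamma8}$. We apply Lemma \ref{inverse} with $K=2t^{2\kappa+1}$ and get, for $|I|=h_0$,
$$\|g_t\|_{L^2(I)}\le Ct^{-\frac14+\delta}\left(1+\|g_t\|_{L^2(I)}\right)+Ct^{-\frac12}.$$
Thus $\|g_t\|_{L^2(I)}\le Ct^{-\frac14+\delta}$ for $t$ larger than some constant. For smaller $t$ this follows from Proposition \ref{poly}. It remains to cover a unit interval by intervals of length $h_0$ and to undo the scaling. \qed

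\section{The linearized equation}

Let $\ell(t)=\U(t,s)\ell(s)$ denote the flow of \eqref{lin}, which is real linear. Set $\lambda=2\sigma a^2$ and $Y=(Y_1,Y_2)^T=(\widehat{\Re\ell},\widehat{\Im\ell})^T$.

\begin{lemma}\label{linear}
For $t,s\ge1$ and $\xi\ne0$,
\begin{equation}\label{mult}
|Y(t,\xi)|\le C\Big(1+\min\Big\{\Big|\log\frac ts\Big|,\ \log_+\frac1{|\xi|}\Big\}\Big)|Y(s,\xi)| .
\end{equation}
There is a real matrix $G(\tau)$, bounded on $(0,\infty)$ together with its inverse, such that
\begin{equation}\label{low}
Y(t,\xi)=\lambda\,\log_+\!\big(\min\{t,\xi^{-2}\}\big)\,Y_1(1,\xi)\,G(t\xi^2)\begin{pmatrix}0\\1\end{pmatrix}+O\big(|Y(1,\xi)|\big).
\end{equation}
The entry $G_{12}$ is continuous and not identically zero on $(0,1)$. Finally, for each $\xi\neq0$, $e^{it\xi^2-i\sigma a^2\log t}\,\hat\ell(t,\xi)$ has a limit as $t\to\infty$.
\end{lemma}

\begin{proof}
In the variable $\tau=t\xi^2$ the equation is
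\begin{equation}\label{ode}
Y_1'=Y_2,\qquad Y_2'=\Big(-1+\frac\lambda\tau\Big)Y_1 .
\end{equation}
For $\tau\ge1+|\lambda|$ let $W_\pm=Y_1\pm iY_2-\frac\lambda{4\tau}(Y_1\mp iY_2)$. Then $|W_+|+|W_-|$ is comparable to $|Y|$, and
$$W_\pm'=\mp i\Big(1-\frac\lambda{2\tau}\Big)W_\pm+O\big(\tau^{-2}|Y|\big).$$
So all solutions are bounded on $[1,\infty)$, and $e^{i\tau-i\frac\lambda2\log\tau}W_+$ converges. Since $\hat\ell=Y_1+iY_2$, the last assertion follows.

For $\tau\le1$ we introduce
$$L(\tau)=\begin{pmatrix}1&0\\\lambda\log\tau&1\end{pmatrix}.$$
The vector $L^{-1}Y$ solves a linear system whose coefficients are $O(1+\log^2\tau)$, and so are integrable at zero. Hence \eqref{ode} has a real fundamental matrix $R$, of determinant one, with
$$R(\tau)=L(\tau)\big(\mathrm{Id}+O(\tau(1+\log^2\tau))\big),\qquad\tau\le1.$$
Set $G(\tau)=R(\tau)L(\min\{\tau,1\})^{-1}$. Then $G$ and $G^{-1}$ are bounded on $(0,\infty)$, both are $\mathrm{Id}+O(\sqrt\tau)$ for $\tau\le1$, and
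$$Y(t,\xi)=G(t\xi^2)\,L\Big(\frac{\min\{t\xi^2,1\}}{\min\{s\xi^2,1\}}\Big)\,G(s\xi^2)^{-1}\,Y(s,\xi).$$
This gives \eqref{mult}. Taking $s=1$ and using that $|\xi|\log|\xi|$ is bounded for $|\xi|\le1$, it also gives \eqref{low}. Lastly, $G_{12}=R_{12}$ is the first component of a nonzero solution of \eqref{ode}, so it cannot vanish on an interval.
\end{proof}

For $T\ge1$ we define
$$\|f\|_{[T]}=\|f\|_{L^\infty([T,2T],H^1)}+\|f\|_{L^4([T,2T],L^\infty)},\qquad\mathcal IF(t)=\int_t^\infty\U(t,s)F(s)\,ds .$$
By \eqref{mult}, the norm of $\U(t,s)$ on $L^2$ and on $H^1$ is at most $C(1+|\log(t/s)|)$. We combine this with the Strichartz estimate $\|e^{it\partial_x^2}f\|_{L^4L^\infty}\le C\|f\|_2$, treating $\frac\lambda t\Re\ell$ as a source term on $[T,2T]$. We obtain
\begin{align}
\|\ell\|_{[T]}&\le C(1+\log T)\|\ell(1)\|_{H^1},\label{hom}\\
\|\mathcal IF\|_{[T]}&\le C\sum_{j\ge0}(1+j)\int_{2^jT}^{2^{j+1}T}\|F(s)\|_{H^1}\,ds .\label{inhom}
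\end{align}

\section{Scattering properties}

We write $\mathcal F(\eps)=i\sigma N(\eps)/t$, so that
\begin{equation}\label{duhamel}
\eps(t)=\U(t,1)\eps_0+\int_1^t\U(t,s)\mathcal F(\eps)(s)\,ds .
\end{equation}

\subsection{The growth of the mass}

\begin{lemma}\label{small}
For $t\ge1$ we have $D(t)\le C$, and $M(t)\le C_\beta t^\beta$ for every $\beta>0$.
\end{lemma}

\begin{proof}
Let $m=\sup_Im_I$. By Proposition \ref{locmass}, $m\le C_\delta t^{2\delta}$ for all $\delta>0$, and in particular $m^2\le C\sqrt t$. From \eqref{sob},
\begin{equation}\label{46}
\|\eps\|_4^4\le m\big(t^{-\frac12}M^2+2MD\big),\qquad\|\eps\|_6^6\le Cm^2\big(t^{-1}M^2+D^2\big).
\end{equation}
The first inequality gives $Z^2\le CM^2/t+Ct^{-1/2}D^2$, while \eqref{Z} gives $Z^2\le D^2+CM^2/t$. In \eqref{laws} we use the former bound inside the integral and the latter outside. This yields
$$D(t)^2\le C+C\frac{M(t)^2}t+C\int_1^t\Big(\frac{M(s)^2}{s^2}+\frac{D(s)^2}{s^{3/2}}\Big)ds .$$

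Suppose that $M\le Ct^\beta$ for some $\beta>0$, $\beta\ne\frac12$. This holds for large $\beta$ by Proposition \ref{poly}. Gronwall's lemma gives $D\le Ct^{(\beta-\frac12)_+}$. Then, by \eqref{46},
$$\|N(\eps)\|_2\le C\big(\|\eps\|_4^2+\|\eps\|_6^3\big)\le C_\delta\,t^{\beta_*+2\delta},\qquad\beta_*=\max\Big\{\frac\beta2,\ \beta-\frac14\Big\}.$$
By \eqref{duhamel} and \eqref{mult}, $M\le Ct^{\beta'}$ for every $\beta'>\beta_*$. A finite number of iterations reaches any positive exponent. Once $\beta<\frac12$, we have $D\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, part i)}
From now on $\eps_0$ is any function in $H^1$. Existence and uniqueness follow from \S2. Recall that $\|fg\|_{H^1}\le C(\|f\|_\infty\|g\|_{H^1}+\|f\|_{H^1}\|g\|_\infty)$. If $\|f\|_{[T]},\|g\|_{[T]}\le R$, H\"older's inequality in time therefore gives
\begin{equation}\label{nonlin}
\int_T^{2T}\|\mathcal F(f)-\mathcal F(g)\|_{H^1}\,ds\le C\big(T^{-\frac14}R+T^{-\frac12}R^2\big)\|f-g\|_{[T]} .
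\end{equation}

We begin with asymptotic completeness. The Strichartz estimate applied to \eqref{eqeps}, and Lemma \ref{small} with $\beta=\frac1{48}$, give
$$\|\eps\|_{[T]}\le C\sup_{[T,2T]}\big(\|\eps\|_{H^1}+\|\eps\|_{H^1}^3\big)\le CT^{\frac1{16}}.$$
By \eqref{nonlin} with $g=0$ and by \eqref{inhom}, $\|\mathcal I\mathcal F(\eps)\|_{[T]}\le CT^{-1/8}$. The function
\begin{equation}\label{ell}
\ell=\eps+\mathcal I\mathcal F(\eps)
\end{equation}
solves \eqref{lin}, and $\|\ell(1)\|_{H^1}\le C$. Now \eqref{hom} and \eqref{ell} show that $\|\eps\|_{[T]}\le C(1+\log T)$. A second use of \eqref{nonlin} and \eqref{inhom} gives
\begin{equation}\label{final}
\int_T^{2T}\|\mathcal F(\eps)\|_{H^1}ds+\|\eps-\ell\|_{[T]}\le CT^{-\frac14}(1+\log T)^2,
\end{equation}
which contains \eqref{rate}. By \eqref{mult}, a solution of \eqref{lin} that tends to zero in $L^2$ vanishes identically, so $\ell$ is unique.

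We turn to the wave operator. Let $\ell$ be any $H^1$ solution of \eqref{lin}. By \eqref{hom}, \eqref{inhom} and \eqref{nonlin}, for $T_0$ large the map $r\mapsto-\mathcal I\mathcal F(\ell+r)$ is a contraction of the ball
$$\Big\{r\in\mathcal C([T_0,\infty),H^1)\ :\ \sup_{T\ge T_0}\|r\|_{[T]}\le1\Big\}.$$
Its fixed point tends to zero in $H^1$, and $\eps=\ell+r$ solves \eqref{eqeps} for $t\ge T_0$. By Proposition \ref{poly} and scaling, this solution extends to all $t>0$. So the map $\eps_0\mapsto\ell(1)$ is onto. If two solutions have the same $\ell$, then by \eqref{ell} and \eqref{final} they give fixed points in the same ball for $T_0$ large. Hence they coincide. \qed

\subsection{Proof of Theorem \ref{main}, part ii), and of Theorem \ref{scat}}
Let $\hat u_+(\xi)$ be the limit given by Lemma \ref{linear}. By \eqref{mult}, both $|\hat\ell(t,\xi)|$ and $|\hat u_+(\xi)|$ are bounded by
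$$b(\xi)=C\Big(1+\log_+\frac1{|\xi|}\Big)|Y(1,\xi)| .$$
We have $b\in L^1\cap L^{4/3}$ and $\xi b\in L^2$. By dominated convergence and the Hausdorff--Young inequality, $\ell(t)-\ell_+(t)\to0$ in $L^4\cap L^\infty$, and its derivative tends to zero in $L^2$. Moreover $\ell_+(t)\to0$ in $L^4\cap L^\infty$, by the dispersive estimate and approximation of $\hat u_+$ in $L^1\cap L^{4/3}$. With \eqref{rate} we obtain the first assertion of Theorem \ref{scat}, and also
\begin{equation}\label{decay}
\|\eps(t)\|_\infty+\|\eps(t)\|_4\to0,\qquad\|\rho(t)-2a\Re\ell(t)\|_2\to0 .
\end{equation}
By \eqref{mult} and dominated convergence, $\|\ell(t)\|_2=o(\log t)$. This proves \eqref{new}. The bound on $\|v_x\|_2$ is in Lemma \ref{small}.

To prove optimality we may increase $\omega$, and so assume that $\omega(t)\log t\to\infty$. Take a compact interval $J\subset(0,1)$, with nonempty interior, on which $G_{12}$ does not vanish. If $\ell(1)$ is real and has spectrum in $\{\xi:t\xi^2\in J\}$, then \eqref{low} gives, for large $t$,
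$$\|\Re\ell(t)\|_2\ge c\,\log t\,\|\ell(1)\|_{H^1}.$$
By the uniform boundedness principle there is one $\ell(1)\in H^1$ for which $\|\Re\ell(t)\|_2$ is not $O(\omega(t)\log t)$. We take the corresponding $\eps_0$ from part i), and conclude by \eqref{rate} and \eqref{decay}.

It remains to examine condition \eqref{log}. Since $\|\eps(s)\|_{H^1}\le C(1+\log s)$, we have $\|N(\eps(s))\|_1\le C(1+\log s)^3$. Interpolating with \eqref{final},
$$\int_T^{2T}\|\mathcal F(\eps)\|_{4/3}\,ds\le CT^{-\frac18}(1+\log T)^3 .$$
By \eqref{ell}, \eqref{mult} and the Hausdorff--Young inequality, the Fourier transform of $\Re(\ell(1)-\eps_0)$ is in $L^4$. As $\log|\xi|\in L^4(-1,1)$, condition \eqref{log} is equivalent to
$$\log_+\frac1{|\xi|}\;Y_1(1,\xi)\in L^2 .$$
If this holds, \eqref{low} bounds $|\hat\ell(t,\xi)|$ by a fixed $L^2$ function. Then $u_+\in L^2$ and $\ell(t)-\ell_+(t)\to0$ in $L^2$. If it fails, \eqref{low}, the boundedness of $G^{-1}$ and monotone convergence give $\|\ell(t)\|_2\to\infty$. In both cases \eqref{rate} transfers the conclusion to $\eps$. \qed

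\section{A remark on the binormal flow}

We prove Corollary \ref{corner}. Let $G_a$ be a curve with filament function $\sqrt2\,ae^{ix^2/4}$ and $G_a(0)=0$. It is proved in \cite{GRV} that $G_a(x)/x$ tends to unit vectors $A^\pm$ as $x\to\pm\infty$, and that the angle $\vartheta$ between $A^+$ and $-A^-$ satisfies $\sin\frac\vartheta2=e^{-\pi a^2}$.

By Theorem \ref{main}, $|\chi_t|=\sqrt2\,|u|\le C/\sqrt t$. This gives $\chi_0$ and the bound $|\chi(t)-\chi_0|\le C\sqrt t$. The rescaled curve
$$\chi^\mu(x)=\frac{\chi(\mu^2,\mu x)-\chi(\mu^2,0)}{\mu}$$
has filament function $\sqrt2\,e^{ix^2/4}\,\overline v(\mu^{-2},x/\mu)$, which converges uniformly to that of $G_a$ as $\mu\downarrow0$. The parallel frame solves a linear differential equation in $x$ whose coefficients are the real and imaginary parts of this function. Hence there are rotations $R_\mu$ such that $R_\mu\chi^\mu\to G_a$ locally uniformly. For fixed $K$ and $h=\mu K$ we deduce
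$$\limsup_{h\downarrow0}\Big|R_{h/K}\,\frac{\chi_0(\pm h)-\chi_0(0)}h-\frac{G_a(\pm K)}K\Big|\le\frac{2C}K .$$
Angles are invariant under rotations, and $G_a(\pm K)/K\to\pm A^\pm$. Letting $K\to\infty$ ends the proof. \qed

\section{A technical lemma}

\begin{lemma}\label{tech}
There are entire $\mathbb C^2$-valued functions $\phi_0(z)$ and $\psi_0(z)$, bounded for $\Im z\le0$, such that $e^{iz^2/8}\phi_0$ and $e^{-iz^2/8}\psi_0$ solve
\begin{equation}\label{model}
\Psi'=\Big(\frac{iz}4\Sigma+Q(a)\Big)\Psi,
\end{equation}
and $\det(\phi_0,\psi_0)=e^{-\sigma\pi a^2}$. For fixed $\Im z\le0$,
$$\lim_{\Re z\to-\infty}(|\phi_{0,1}|,|\phi_{0,2}|)=(1,0),\qquad\lim_{\Re z\to+\infty}(|\psi_{0,1}|,|\psi_{0,2}|)=(0,1).$$
\end{lemma}

\begin{proof}
We use the following properties of the parabolic cylinder functions $D_\mu$, from \cite[\S\S16.5--16.61]{WW}. They are entire, and
$$D_\mu'+\tfrac\zeta2D_\mu=\mu D_{\mu-1},\qquad D_{\mu-1}'-\tfrac\zeta2D_{\mu-1}=-D_\mu .$$
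As $|\zeta|\to\infty$,
$$e^{\zeta^2/4}D_\mu(\zeta)=\begin{cases}
\zeta^\mu\big(1+O(|\zeta|^{-2})\big),&-\frac\pi2\le\arg\zeta\le\frac\pi4,\\[1mm]
O\big(|\zeta^\mu|+|e^{\zeta^2/2}\zeta^{-\mu-1}|\big),&-\frac{3\pi}4\le\arg\zeta\le-\frac\pi2 .
\end{cases}$$
Let $c=e^{i\pi/4}/\sqrt2$, $\zeta=cz$ and $\nu=-i\sigma a^2$, and define
$$\psi_0(z)=c^{-\nu}e^{\zeta^2/4}\Big(-\frac a{\sqrt2\,c}\,D_{\nu-1}(\zeta),\ D_\nu(\zeta)\Big),\qquad\phi_0(z)=\Big(\overline{\psi_{0,2}(-\overline z)},\ \sigma\,\overline{\psi_{0,1}(-\overline z)}\Big).$$
Since $\zeta^2/4=iz^2/8$ and $c^2\nu=\sigma a^2/2$, the recurrence relations show that $e^{-iz^2/8}\psi_0$ solves \eqref{model}. The map
$$(\Psi_1(z),\Psi_2(z))\mapsto\big(\overline{\Psi_2(-\overline z)},\ \sigma\overline{\Psi_1(-\overline z)}\big)$$
preserves the solutions of \eqref{model}, so $e^{iz^2/8}\phi_0$ is a solution too.

The half-plane $\Im z\le0$ corresponds to $-\frac{3\pi}4\le\arg\zeta\le\frac\pi4$. We have $\Re\nu=0$, and $\Re\zeta^2\le0$ in the second sector above. Hence $\psi_0$ and $\phi_0$ are bounded in this half-plane. In the first sector $\psi_0=(0,z^\nu)+O(|z|^{-1})$, which gives the stated limits. Finally the determinant is constant, and at $z=-is$ it equals $|\psi_{0,2}|^2-\sigma|\psi_{0,1}|^2$. As $s\to+\infty$ this tends to $|(-is)^\nu|^2=e^{-\sigma\pi a^2}$.
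\end{proof}

\end{document}
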